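\documentclass[reqno,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\muH}{\mu_{\mathrm{Hil}}}
\newcommand{\muB}{\mu_{\mathrm{Bl}}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\title{Hyperbolic Structures Minimise the Hilbert Volume of Convex Projective Manifolds}
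\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a manifold admitting a complete hyperbolic metric of finite volume. We show that every properly convex projective structure on $M$ has Hilbert volume at least the hyperbolic volume, with equality only for hyperbolic structures. In dimension at least three, this was known only up to a dimensional constant. We also obtain a sharp bound for maps of non-zero degree, and sharp topological lower bounds for the volume of all closed properly convex manifolds of dimension $2$, $3$ and $4$. The proofs rest on a comparison of two gauge support functions of a convex cone, given by its Cheng--Yau affine sphere and by its caps of constant volume. This comparison shows that the Hilbert measure of any properly convex domain dominates its Blaschke measure.
\end{abstract}

\maketitle

\section*{Introduction}

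This article determines the least volume of a convex projective structure on a hyperbolic manifold. Throughout, $d\geq2$, manifolds are connected and without boundary, $|\cdot|$ denotes the Lebesgue measure of a set, and $\kappa_d$ is the volume of the unit ball of $\R^d$.

\subsection*{Volumes of convex projective manifolds}

A \emph{properly convex manifold} is a quotient $M=\P(\C)/\Gamma$, where $\C\subset\R^{d+1}$ is an open proper convex cone and $\Gamma<\mathrm{SL}^{\pm}(\R^{d+1})$ is a discrete subgroup preserving $\C$ and acting freely on $\P(\C)$. The Hilbert metric of $\P(\C)$ descends to $M$. The total mass $\Vol(M)$ of its Busemann measure $\muH$ is the \emph{Hilbert volume} of $M$; see \cite{Mar}.

We call $\C$ \emph{Lorentzian}, and $M$ \emph{hyperbolic}, when $\P(\C)$ is an ellipsoid. In that case the Hilbert metric is Riemannian of curvature $-1$.

Mostow rigidity fails in this larger class. In every dimension, bending \cite{JM} produces continuous families of properly convex structures on some closed hyperbolic manifolds. The basic volume problem is whether the hyperbolic structure is the smallest one.

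For closed surfaces, Adeboye and Cooper \cite{AC} gave a lower bound for the area in terms of the genus and of the triangle invariants. For $d\geq3$, Adeboye, Bray and Constantine \cite{ABC} adapted the barycentre method of Besson, Courtois and Gallot \cite{BCG} to Hilbert metrics. They proved that, for a strictly convex structure on a closed hyperbolic manifold, the ratio of the Hilbert volume to the hyperbolic volume is bounded below by a positive constant depending only on $d$. Bray and Constantine \cite{BC} extended that approach to finite volume. The method compares a Finsler norm with a Euclidean one, which costs a constant. To our knowledge, it has remained open whether the ratio is always at least $1$.

\subsection*{The sharp volume inequality}

We settle this problem with no assumption of compactness or strict convexity, and no assumption on the ends.

\begin{maintheorem}\label{thm:min}
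Let $M$ be a properly convex manifold of dimension $d\geq2$. Assume that the underlying manifold admits a complete hyperbolic metric of finite volume $V_0$. Then
\[
\Vol(M)\geq V_0\,,
\]
with equality if and only if the projective structure is hyperbolic and of finite volume.
\end{maintheorem}

For $d\geq3$, this is a special case of the following degree theorem.

\begin{maintheorem}\label{thm:deg}
Let $M$ be an oriented properly convex manifold of dimension $d\geq3$. Let $N$ be an oriented complete Riemannian $d$-manifold of finite volume, with sectional curvature in $[-b,-1]$ for some $b\geq1$. Every proper map $f:M\to N$ satisfies
\[
\Vol(M)\geq|\deg f|\,\Vol(N)\,.
\]
If equality holds, then $M$ is hyperbolic and $f$ is properly homotopic to a Riemannian covering.
\end{maintheorem}

Many closed properly convex manifolds carry no hyperbolic metric \cite{Ben,Kap,RSS}. In low dimension we obtain sharp bounds which also apply to them. We write $\|M\|$ for the simplicial volume and $v_3$ for the volume of the regular ideal hyperbolic tetrahedron.

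\begin{maintheorem}\label{thm:low}
Let $M$ be a properly convex $d$-manifold of finite Hilbert volume.
\begin{enumerate}[label=(\arabic*)]
\item If $d=2$, then $M$ has finite type and $\Vol(M)\geq-2\pi\chi(M)$.
\item If $d=3$ and $M$ is closed and orientable, then $\Vol(M)\geq v_3\|M\|$.
\item If $d=4$ and $M$ is closed, then $\Vol(M)\geq\frac{4\pi^2}{3}\chi(M)$.
\end{enumerate}
In each case, equality holds if and only if $M$ is hyperbolic.
\end{maintheorem}

\begin{maincorollary}\label{cor:weeks}
Among closed orientable properly convex $3$-manifolds of non-zero simplicial volume, the Weeks manifold with its hyperbolic structure is the only one of least Hilbert volume.
\end{maincorollary}

\begin{remark}
Tamburelli has recently proved that closed properly convex $4$-manifolds satisfy $\chi\geq0$ \cite{Tam1}, and has studied the positivity of simplicial volume in this setting \cite{Tam2}. Theorem~\ref{thm:low} bounds these invariants from above.
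\end{remark}

\subsection*{Two gauges on a convex cone}

We phrase our main estimate in the language of Ablondi \cite{Abl}. He treats an arbitrary proper convex cone $\C$ as the light cone of a flat spacetime, with the Cheng--Yau affine sphere $\Sigma_\C$ in the role of the unit hyperboloid. The support function $\omega_\C$ of $\Sigma_\C$ then serves as a \emph{gauge}. Other support functions are measured against it, and it defines a \emph{cosmological time}. On the cone itself, this time is the function $\T$ equal to $t$ on $t\Sigma_\C$.

Ablondi observes that Vinberg's characteristic function \cite{Vin} provides another invariant gauge. We show that the two constructions are ordered, and that the order is strict unless $\C$ is Lorentzian. Geometrically, this is a volume comparison with Minkowski space. In the statement below, $\theta_\C\geq1$ is an explicit invariant measuring how far the bounded sections of $\C$ are from ellipsoids (Definition~\ref{def:theta}).

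\begin{maintheorem}\label{thm:cap}
Let $\C\subset\R^{d+1}$ be an open proper convex cone and let $X\in\C$. The hyperplane tangent at $X$ to the level set of $\T$ cuts off from $\C$ a bounded cap, of volume at most
\[
\frac{1}{\theta_\C}\,\frac{\kappa_d}{d+1}\,\T(X)^{d+1}\,.
\]
This cap has volume $\frac{\kappa_d}{d+1}\T(X)^{d+1}$ if and only if $\C$ is Lorentzian.
\end{maintheorem}

The affine sphere carries a Riemannian metric, the \emph{Blaschke metric}. Let $\muB$ be its volume measure, transported radially to $\P(\C)$.

\begin{maintheorem}\label{thm:dens}
For every open proper convex cone $\C$, one has $\muH\geq\theta_\C\,\muB$ on $\P(\C)$. If the densities of $\muH$ and $\muB$ agree at a single point, then $\C$ is Lorentzian.
\end{maintheorem}

Theorems~\ref{thm:min}, \ref{thm:deg} and~\ref{thm:low} follow by applying Riemannian results to the Blaschke metric. The proofs show that all their lower bounds may be multiplied by $\theta_\C$.

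\subsection*{Relation with earlier work}

Benoist and Hulin \cite{BH} proved that the Hilbert and Blaschke metrics are bi-Lipschitz with constants depending only on $d$. This gives $\muH\geq c_d\,\muB$ for some $c_d>0$, and Theorem~\ref{thm:dens} says that the best constant is $1$.

The idea of reaching Hilbert geometry through Calabi's curvature bound for the Blaschke metric is due to Tholozan \cite{Tho}, who used it to bound the volume entropy. He also showed that the Hilbert length spectrum of a closed convex projective surface dominates a Fuchsian one, which suggests a different route to Theorem~\ref{thm:min} for closed surfaces.

The link between the Hessian of the characteristic function and the isotropic constant, behind Proposition~\ref{prop:MA}, was exploited by Klartag \cite{Kla} for Mahler volumes. The characteristic function and the affine sphere are also studied together by Fox \cite{Fox1,Fox2}. We claim no novelty for that link itself. Our contribution is to turn it into the sharp volume statements above.

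\subsection*{Organisation of the article}

Sections~\ref{sec:hil} and~\ref{sec:aff} collect the background on Hilbert geometry and on affine spheres. Section~\ref{sec:gauge} introduces the second gauge and compares it with $\omega_\C$. In Section~\ref{sec:comp} we deduce Theorems~\ref{thm:cap} and~\ref{thm:dens}, and Section~\ref{sec:vol} contains the applications to manifolds. Appendix~\ref{sec:HT} explains why the method does not cover the Holmes--Thompson volume.

\section{Background on Hilbert geometry and convex bodies}\label{sec:hil}

In this section we fix coordinates and prove two classical volume estimates.

Let $\C\subset\R^{d+1}$ be an open proper convex cone. We call linear coordinates \emph{admissible} if they preserve Lebesgue measure and if, in these coordinates,
\[
\C=\{t(x,1)\mid x\in\Omega,\ t>0\}
\]
for a bounded convex domain $\Omega\subset\R^d$ containing $0$. We then identify $\P(\C)$ with $\Omega$. The polar domain
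\[
\Omega^*=\{y\in\R^d\mid x\cdot y<1\ \text{for all}\ x\in\overline\Omega\}
\]
is also a bounded convex domain containing $0$.

\begin{definition}[Hilbert measure]
For $x\in\Omega$, let $p_x(\xi)=\inf\{t>0\mid x+\xi/t\in\Omega\}$. The \emph{Hilbert norm} at $x$ is $\xi\mapsto\frac12\bigl(p_x(\xi)+p_x(-\xi)\bigr)$. Denoting its unit ball by $B_x$, we set
\[
\muH=\frac{\kappa_d}{|B_x|}\,\dif x\,.
\]
\end{definition}

The Hilbert norm is projectively invariant, so $\muH$ does not depend on the coordinates \cite{Mar}. Its density is continuous.

\begin{lemma}\label{lem:ball}
For every $x\in\Omega$, one has $|B_x|\leq|\Omega|$.
\end{lemma}
\begin{proof}
We use polar coordinates and the convexity of $t\mapsto t^{-d}$:
\[
|B_x|=\frac1d\int_{\mathbb S^{d-1}}\Bigl(\frac{p_x(\xi)+p_x(-\xi)}2\Bigr)^{-d}\dif\xi
\leq\frac1d\int_{\mathbb S^{d-1}}\frac{p_x(\xi)^{-d}+p_x(-\xi)^{-d}}2\,\dif\xi=|\Omega|\,.\qedhere
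\]
\end{proof}

For a bounded convex domain $K\subset\R^d$, let $\Cov(K)$ be the covariance matrix of the uniform probability measure on $K$.

\begin{definition}[Inertia ratio]\label{def:theta}
The \emph{inertia ratio} of $K$ is the affine invariant
\[
\theta(K)=\frac{\kappa_d}{|K|}\sqrt{\det\bigl((d+2)\Cov(K)\bigr)}\,.
\]
We let $\theta_\C$ be the infimum of $\theta(K)$ over all non-empty bounded hyperplane sections $K$ of $\C$.
\end{definition}

The next lemma is Blaschke's classical inequality. It shows that $\theta_\C\geq1$.

\begin{lemma}\label{lem:inertia}
One has $\theta(K)\geq1$, with equality if and only if $K$ is an ellipsoid.
\end{lemma}
\begin{proof}
After an affine transformation, $K$ has volume $\kappa_d$, barycentre $0$ and covariance $\lambda\,\mathrm{Id}$. Then $\theta(K)=((d+2)\lambda)^{d/2}$. Let $B$ be the unit ball. As $|K\setminus B|=|B\setminus K|$,
\[
d\,\kappa_d\Bigl(\lambda-\frac1{d+2}\Bigr)=\int_K\|z\|^2\dif z-\int_B\|z\|^2\dif z
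=\int_{K\setminus B}(\|z\|^2-1)\,\dif z+\int_{B\setminus K}(1-\|z\|^2)\,\dif z\,.
\]
The right-hand side is non-negative, and it vanishes if and only if $K=B$.
\end{proof}

\section{Background on affine spheres}\label{sec:aff}

This section states the results from affine differential geometry that we use. We refer to \cite{LSZH} for the theory, and to \cite[Sections 2 and 4]{Abl} for the description by support functions.

\begin{theorem}[Cheng--Yau \cite{CY77,CY86}, Gigena \cite{Gig}]\label{thm:CY}
Every open proper convex cone $\C$ contains a unique complete hyperbolic affine sphere $\Sigma_\C$ which is asymptotic to $\partial\C$ and whose affine normal is the position vector. It projects diffeomorphically onto $\P(\C)$, and its Blaschke metric $h$ is complete.

In admissible coordinates, its support function
\[
\omega_\C(y)=\sup_{X\in\Sigma_\C}X\cdot(y,-1)
\]
is smooth, negative and convex on $\Omega^*$. It extends continuously to $\overline{\Omega^*}$ and satisfies
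\begin{equation}\label{eq:CY}
\det\Hess\omega_\C=(-\omega_\C)^{-d-2}\ \text{ in }\Omega^*,\qquad\omega_\C=0\ \text{ on }\partial\Omega^*.
\end{equation}
The tangent hyperplanes of $\Sigma_\C$ are the hyperplanes $\{X\mid X\cdot(y,-1)=\omega_\C(y)\}$ with $y\in\Omega^*$.
\end{theorem}

By uniqueness, $\Sigma_\C$ and $h$ are invariant under the elements of $\mathrm{SL}^\pm(\R^{d+1})$ preserving $\C$. Hence $h$ descends to a complete metric on every properly convex manifold. By the definition of the affine normal, the volume density of $h$ at $X\in\Sigma_\C$ is
\begin{equation}\label{eq:vol}
(\xi_1,\dots,\xi_d)\longmapsto|\det(\xi_1,\dots,\xi_d,X)|\,.
\end{equation}
If $\C$ is Lorentzian, then $\Sigma_\C$ is a hyperboloid and $h$ is the Hilbert metric.

The difference $A$ between the induced affine connection and the Levi-Civita connection $\nabla$ of $h$ is the \emph{cubic form}. It is a totally symmetric trace-free $3$-tensor. In an orthonormal frame, we write $A_i$ for the symmetric matrix $(A_{ijk})_{j,k}$, and we set
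\[
P=\sum_iA_i^2,\qquad a=\tr P=\|A\|^2,\qquad p=\tr(P^2),\qquad q=\sum_{i,j}\|[A_i,A_j]\|^2 .
\]
Here the squared norm of a tensor is the sum of the squares of all its components.

\begin{proposition}[Calabi \cite{Cal}; see also \cite{LSZH}]\label{prop:Calabi}
Let $R_{-1}$ be the curvature tensor of constant curvature $-1$. The curvature of $h$ satisfies
\[
R(e_i,e_j)=R_{-1}(e_i,e_j)-[A_i,A_j]\,,\qquad\Ric=-(d-1)h+P\geq-(d-1)h\,.
\]
Moreover,
\begin{equation}\label{eq:Bochner}
\tfrac12\Delta a=\|\nabla A\|^2+q+p-(d+1)a\,.
\end{equation}
\end{proposition}

We shall compute in coordinates chosen according to the point under consideration.

\begin{lemma}[Adapted coordinates]\label{lem:adapted}
For every $X_0\in\Sigma_\C$, there are admissible coordinates in which $X_0=(0,1)$ and the tangent hyperplane of $\Sigma_\C$ at $X_0$ is $\{X_{d+1}=1\}$. In these coordinates $\omega_\C(0)=-1$, and the density of $\muB$ at $0\in\Omega$ is $1$.
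\end{lemma}
\begin{proof}
By Theorem~\ref{thm:CY}, the tangent hyperplane at $X_0$ is $\{\ell=1\}$ for a linear form $\ell$ which is positive on $\overline\C\setminus\{0\}$. Choose a basis $e_1,\dots,e_d$ of $\ker\ell$ with $|\det(e_1,\dots,e_d,X_0)|=1$, and set $e_{d+1}=X_0$. This basis defines admissible coordinates.

The tangent hyperplane is $\{X\cdot(0,-1)=-1\}$, so $\omega_\C(0)=-1$. The radial parametrisation $x\mapsto t(x)(x,1)$ of $\Sigma_\C$ satisfies $t(0)=1$ and $\dif t(0)=0$. Its partial derivatives at $0$ are therefore $e_1,\dots,e_d$, and \eqref{eq:vol} gives the last assertion.
\end{proof}

\section{The floating gauge of a convex cone}\label{sec:gauge}

In this section we work in arbitrary admissible coordinates. We introduce a second gauge, and show that it is a subsolution of \eqref{eq:CY}.

For $y\in\Omega^*$, set
\[
\Omega_y=\Bigl\{\frac{x}{1-x\cdot y}\Bigm|x\in\Omega\Bigr\}\,.
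\]
This is the image of the bounded section $\C\cap\{X\cdot(y,-1)=-1\}$ under the projection onto the first $d$ coordinates, which is an affine isomorphism on that hyperplane. Hence $\Omega_y$ is a bounded convex domain with $\theta(\Omega_y)\geq\theta_\C$. Note that $\Omega_0=\Omega$.

The map $x\mapsto x/(1-x\cdot y)$ has Jacobian $(1-x\cdot y)^{-d-1}$, so
\begin{equation}\label{eq:phi}
\varphi(y):=|\Omega_y|=\int_\Omega\frac{\dif x}{(1-x\cdot y)^{d+1}}\,.
\end{equation}
Up to a constant factor, $\varphi$ is a restriction of Vinberg's characteristic function of the polar cone.

\begin{definition}[Floating gauge]
The \emph{floating gauge} of $\C$ is the smooth negative function
\[
v_\C=-\Bigl(\frac{\kappa_d}{\varphi}\Bigr)^{1/(d+1)}\quad\text{on }\Omega^*.
\]
\end{definition}

For $s>0$, the cap $\C\cap\{X\cdot(y,-1)>-s\}$ has volume $s^{d+1}\varphi(y)/(d+1)$. The hyperplanes $\{X\cdot(y,-1)=v_\C(y)\}$ thus all cut off the same volume $\kappa_d/(d+1)$.

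\begin{lemma}\label{lem:bdry}
The function $v_\C$ extends continuously by $0$ to $\partial\Omega^*$.
\end{lemma}
\begin{proof}
A point $z$ with $1+z\cdot y>0$ lies in $\Omega_y$ as soon as $z/(1+z\cdot y)\in\Omega$. As $\Omega^*$ is bounded and $0\in\Omega$, all the $\Omega_y$ contain a fixed ball centred at $0$.

Let $y$ tend to $y_0\in\partial\Omega^*$, and choose $x_0\in\overline\Omega$ with $x_0\cdot y_0=1$. The point $x_0/(1-x_0\cdot y)$ belongs to $\overline{\Omega_y}$ and goes to infinity. By convexity, $|\Omega_y|\to+\infty$.
\end{proof}

\begin{proposition}\label{prop:MA}
For all $y\in\Omega^*$,
\[
\Hess v_\C(y)=(d+2)\,(-v_\C(y))\,\Cov(\Omega_y)\,.
\]
In particular $\Hess v_\C$ is positive definite, and
\begin{equation}\label{eq:MA}
\det\Hess v_\C(y)=\theta(\Omega_y)^2\,(-v_\C(y))^{-d-2}\,.
\end{equation}
\end{proposition}
\begin{proof}
Differentiate \eqref{eq:phi} under the integral sign and substitute $z=x/(1-x\cdot y)$. This gives
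\[
\grad\varphi=(d+1)\int_{\Omega_y}z\,\dif z\,,\qquad\Hess\varphi=(d+1)(d+2)\int_{\Omega_y}zz^\top\dif z\,.
\]
By the chain rule,
\[
\Hess v_\C=(-v_\C)\left(\frac{\Hess\varphi}{(d+1)\varphi}-\frac{d+2}{(d+1)^2}\,\frac{\grad\varphi\,(\grad\varphi)^\top}{\varphi^2}\right)=(d+2)(-v_\C)\Cov(\Omega_y)\,.
\]
Taking determinants, we get
\[
\det\Hess v_\C=(-v_\C)^d\,\theta(\Omega_y)^2\,(\varphi/\kappa_d)^2 .
\]
As $\varphi/\kappa_d=(-v_\C)^{-d-1}$, this is \eqref{eq:MA}.
\end{proof}

\begin{proposition}[Comparison of the gauges]\label{prop:gauges}
On $\Omega^*$, one has
\[
(-v_\C)^{d+1}\geq\theta_\C\,(-\omega_\C)^{d+1}\,.
\]
If $v_\C(y)=\omega_\C(y)$ for some $y\in\Omega^*$, then $\C$ is Lorentzian.
\end{proposition}
\begin{proof}
Set $u=\theta_\C^{-1/(d+1)}v_\C$. By \eqref{eq:MA},
\[
\det\Hess u(y)=\Bigl(\frac{\theta(\Omega_y)}{\theta_\C}\Bigr)^2(-u(y))^{-d-2}\,.
\]
By Lemma~\ref{lem:bdry}, the function $u-\omega_\C$ is continuous on $\overline{\Omega^*}$ and vanishes on $\partial\Omega^*$. Its maximum is therefore non-negative.

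Suppose that this maximum is attained at $y\in\Omega^*$. At that point, $0<\Hess u\leq\Hess\omega_\C$ and $0<-u\leq-\omega_\C$. Hence
\[
(-u)^{-d-2}\leq\Bigl(\frac{\theta(\Omega_y)}{\theta_\C}\Bigr)^2(-u)^{-d-2}\leq\det\Hess\omega_\C=(-\omega_\C)^{-d-2}\leq(-u)^{-d-2}\,.
\]
All these inequalities are then equalities, so that
\begin{equation}\label{eq:contact}
u(y)=\omega_\C(y)\quad\text{and}\quad\theta(\Omega_y)=\theta_\C\,.
\end{equation}
Thus the maximum is $0$, whether it is attained inside or on the boundary. This means that $u\leq\omega_\C$, which is the first assertion.

Now assume that $v_\C(y)=\omega_\C(y)$. As $v_\C\leq u\leq\omega_\C$, we get $\theta_\C=1$, and $u-\omega_\C$ attains its maximum at $y$. By \eqref{eq:contact}, $\theta(\Omega_y)=1$. Lemma~\ref{lem:inertia} shows that $\Omega_y$ is an ellipsoid, so $\C$ is Lorentzian.
\end{proof}

\section{Comparison of the Hilbert and Blaschke measures}\label{sec:comp}

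We now prove Theorems~\ref{thm:cap} and~\ref{thm:dens}. Fix $X_0\in\Sigma_\C$ and use the adapted coordinates of Lemma~\ref{lem:adapted}. We have $\omega_\C(0)=-1$ and $\Omega_0=\Omega$. Proposition~\ref{prop:gauges} at $y=0$ therefore reads
\begin{equation}\label{eq:key}
\frac{\kappa_d}{|\Omega|}\geq\theta_\C\geq1\,,\qquad\text{and }|\Omega|=\kappa_d\text{ only if }\C\text{ is Lorentzian.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:cap}]
By homogeneity, we may assume that $\T(X)=1$ and take $X_0=X$. The cap is $\C\cap\{X_{d+1}<1\}$. It has volume $|\Omega|/(d+1)$, so \eqref{eq:key} gives the inequality and the necessary condition for equality.

Conversely, let $\C$ be Lorentzian. Then $\theta(\Omega_y)=1$ for all $y$, so \eqref{eq:MA} shows that $v_\C$ solves \eqref{eq:CY}. The maximum principle argument of Proposition~\ref{prop:gauges}, with the two functions exchanged, gives $v_\C=\omega_\C$. Hence $|\Omega|=\kappa_d$.
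\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dens}]
The ratio of the two densities does not depend on the coordinates. At the point $[X_0]$, Lemmas~\ref{lem:adapted} and~\ref{lem:ball} and inequality \eqref{eq:key} give
\[
\frac{\dif\muH}{\dif\muB}=\frac{\kappa_d}{|B_0|}\geq\frac{\kappa_d}{|\Omega|}\geq\theta_\C\geq1\,.
\]
If the left-hand side equals $1$, then $|\Omega|=\kappa_d$, and $\C$ is Lorentzian by \eqref{eq:key}. Since $X_0$ is arbitrary, this proves the theorem.
\end{proof}

\section{Volumes of properly convex manifolds}\label{sec:vol}

In this section $M=\P(\C)/\Gamma$ is a properly convex manifold of finite Hilbert volume, since the inequalities are trivial otherwise. Integrating Theorem~\ref{thm:dens} gives
\begin{equation}\label{eq:global}
\Vol(M)\geq\theta_\C\Vol(M,h)\geq\Vol(M,h)\,,\qquad\text{and }\Vol(M)=\Vol(M,h)\text{ only if }M\text{ is hyperbolic.}
\end{equation}
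By Section~\ref{sec:aff}, $(M,h)$ is complete and satisfies $\Ric\geq-(d-1)h$. By \eqref{eq:global}, it has finite volume.

\subsection{Maps of non-zero degree}

We use the following Riemannian theorem.

\begin{theorem}[Besson--Courtois--Gallot \cite{BCG}, Boland--Connell--Souto \cite{BCS}]\label{thm:BCS}
Let $(M,g)$ and $N$ be oriented complete Riemannian manifolds of finite volume and of the same dimension $d\geq3$. Assume that $\Ric_g\geq-(d-1)g$, and that the sectional curvature of $N$ lies in $[-b,-1]$. Then every proper map $f:M\to N$ satisfies
\[
\Vol(M,g)\geq|\deg f|\Vol(N)\,.
\]
In case of equality, $f$ is properly homotopic to a Riemannian covering.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:deg}]
By \eqref{eq:global} and Theorem~\ref{thm:BCS},
\[
\Vol(M)\geq\Vol(M,h)\geq|\deg f|\Vol(N)\,.
\]
If the outer terms are equal, both inequalities are equalities. The first one shows that $M$ is hyperbolic, so that $h$ is its Hilbert metric. The second one gives the assertion on $f$.
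\end{proof}

\subsection{Dimensions two, three and four}

We first bound the Blaschke volume in dimension four.

\begin{proposition}\label{prop:four}
If $M$ is closed and $d=4$, then $\Vol(M,h)\geq\frac{4\pi^2}{3}\chi(M)$.
\end{proposition}
\begin{proof}
Recall that $\|R_{-1}\|^2=24$ in dimension four, and that $\langle R_{-1},T\rangle=-2\,\mathrm{scal}(T)$ for every algebraic curvature tensor $T$. By Proposition~\ref{prop:Calabi}, the tensor $R-R_{-1}$ has scalar curvature $a$ and squared norm $q$. Hence
\[
\|R\|^2=24-4a+q\,,\qquad\|\Ric\|^2=36-6a+p\,,\qquad\mathrm{scal}=-12+a\,.
\]
The Chern--Gauss--Bonnet formula becomes
\[
32\pi^2\chi(M)=\int_M\bigl(\|R\|^2-4\|\Ric\|^2+\mathrm{scal}^2\bigr)\dif\muB=\int_M\bigl(24-4a+q-4p+a^2\bigr)\dif\muB\,.
\]
Integrating \eqref{eq:Bochner} over $M$ gives $5\int_Ma\,\dif\muB\geq\int_M(q+p)\,\dif\muB$. Therefore
\[
32\pi^2\chi(M)\leq\int_M\Bigl(24+\frac15q-\frac{24}5p+a^2\Bigr)\dif\muB\,.
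\]
The Cauchy--Schwarz inequality gives $a^2=(\tr P)^2\leq4p$. We also have
\[
q\leq\sum_{i,j}\bigl(2\|A_iA_j\|^2+2\|A_jA_i\|^2\bigr)=4\sum_{i,j}\tr(A_i^2A_j^2)=4p\,.
\]
Thus $\frac15q-\frac{24}5p+a^2\leq0$, and $32\pi^2\chi(M)\leq24\Vol(M,h)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
We first prove the three inequalities for $\Vol(M,h)$.

\noindent\textbullet\ Let $d=2$. The Gaussian curvature $k$ of $h$ is at least $-1$ and the area is finite, so the negative part of $k$ is integrable. By the theorem of Cohn-Vossen and Huber \cite{Hub}, a complete surface with this property has finite type and satisfies $\int_Mk\,\dif\muB\leq2\pi\chi(M)$. (If $M$ is not orientable, apply it to the orientation cover.) Hence $\Vol(M,h)\geq-2\pi\chi(M)$.

\noindent\textbullet\ Let $d=3$. The scalar curvature of $h$ is at least $-6$. By Perelman's work, a closed orientable Riemannian $3$-manifold with this property has volume at least $v_3\|M\|$; see \cite[Section 93]{KL} and \cite{AST}.

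\noindent\textbullet\ For $d=4$, this is Proposition~\ref{prop:four}.

By \eqref{eq:global}, the same inequalities hold for $\Vol(M)$, and equality forces $M$ to be hyperbolic. Conversely, hyperbolic manifolds give equality. For $d=2,4$ this is the Gauss--Bonnet formula, and for $d=3$ it is the Gromov--Thurston proportionality theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:min}]
For $d=2$ we have $V_0=-2\pi\chi(M)$, and the statement is Theorem~\ref{thm:low}(1).

For $d\geq3$, pass to the orientation cover if necessary. Apply Theorem~\ref{thm:deg} to the identity map from $M$ to the same manifold with its hyperbolic metric. This gives the inequality, and shows that equality forces the structure to be hyperbolic. Conversely, a hyperbolic structure of finite volume has volume $V_0$ by Mostow--Prasad rigidity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weeks}]
By geometrisation and the additivity of simplicial volume \cite{Som}, $v_3\|M\|$ is the total volume of the hyperbolic pieces of $M$. If $\|M\|\neq0$, there is at least one such piece.

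The Weeks manifold is the unique complete orientable hyperbolic $3$-manifold of least volume \cite{GMM,Mil}. By Theorem~\ref{thm:low}(2), $\Vol(M)$ is at least its volume. In case of equality, $M$ is hyperbolic, so it is the Weeks manifold.
\end{proof}

\appendix

\section{The Holmes--Thompson volume}\label{sec:HT}

The Hilbert metric has a second natural volume, due to Holmes and Thompson. Its density is $|B_x^*|/\kappa_d$, where $B_x^*$ is the polar of $B_x$. By the Blaschke--Santal\'o inequality, it is at most the density of $\muH$. We do not prove Theorem~\ref{thm:min} for this smaller volume, and the analogue of Theorem~\ref{thm:dens} is false for it.

Indeed, let $\Omega=-\Omega$ be symmetric and not an ellipsoid. By uniqueness, $\Sigma_\C$ is invariant under $(x,t)\mapsto(-x,t)$. After a volume-preserving rescaling, the coordinates are therefore adapted at the point above $0$. The affine sphere of the polar cone is \cite{Gig}
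\[
\bigl\{-(y,-1)/\omega_\C(y)\bigm|y\in\Omega^*\bigr\}\,.
\]
As $\omega_\C$ is even and $\omega_\C(0)=-1$, this hypersurface passes through $(0,-1)$ with a horizontal tangent hyperplane. Theorem~\ref{thm:cap}, applied to the polar cone, gives $|\Omega^*|<\kappa_d$. Since $B_0=\Omega$, the Holmes--Thompson density at $0$ is smaller than $1$, which is the Blaschke density there.

\begin{thebibliography}{LSZH15}

\bibitem[Abl25]{Abl} A. Ablondi, \emph{Affine deformations of divisible convex cones and affine spacetimes}, arXiv:2506.12172.

\bibitem[ABC19]{ABC} I. Adeboye, H. Bray and D. Constantine, \emph{Entropy rigidity and Hilbert volume}, Discrete Contin. Dyn. Syst. 39 (2019).

\bibitem[AC20]{AC} I. Adeboye and D. Cooper, \emph{The area of convex projective surfaces and Fock--Goncharov coordinates}, J. Topol. Anal. 12 (2020).

\bibitem[AST07]{AST} I. Agol, P. Storm and W. Thurston, \emph{Lower bounds on volumes of hyperbolic Haken 3-manifolds}, J. Amer. Math. Soc. 20 (2007).

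\bibitem[Ben06]{Ben} Y. Benoist, \emph{Convexes divisibles IV}, Invent. Math. 164 (2006).

\bibitem[BH13]{BH} Y. Benoist and D. Hulin, \emph{Cubic differentials and finite volume convex projective surfaces}, Geom. Topol. 17 (2013).

\bibitem[BCG95]{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).

\bibitem[BCS05]{BCS} J. Boland, C. Connell and J. Souto, \emph{Volume rigidity for finite volume manifolds}, Amer. J. Math. 127 (2005).

\bibitem[BC21]{BC} H. Bray and D. Constantine, \emph{Entropy rigidity for finite volume strictly convex projective manifolds}, Geom. Dedicata 214 (2021).

\bibitem[Cal72]{Cal} E. Calabi, \emph{Complete affine hyperspheres I}, Symposia Mathematica X, Academic Press, 1972.

\bibitem[CY77]{CY77} S.-Y. Cheng and S.-T. Yau, \emph{On the regularity of the Monge--Amp\`ere equation $\det(\partial^2u/\partial x_i\partial x_j)=F(x,u)$}, Comm. Pure Appl. Math. 30 (1977).

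\bibitem[CY86]{CY86} S.-Y. Cheng and S.-T. Yau, \emph{Complete affine hypersurfaces I}, Comm. Pure Appl. Math. 39 (1986).

\bibitem[Fox15]{Fox1} D. J. F. Fox, \emph{A Schwarz lemma for K\"ahler affine metrics and the canonical potential of a proper convex cone}, Ann. Mat. Pura Appl. 194 (2015).

\bibitem[Fox26]{Fox2} D. J. F. Fox, \emph{Covolume products of invariant convex bodies and hyperbolic affine spheres}, arXiv:2611.36372.

\bibitem[GMM09]{GMM} D. Gabai, R. Meyerhoff and P. Milley, \emph{Minimum volume cusped hyperbolic three-manifolds}, J. Amer. Math. Soc. 22 (2009).

\bibitem[Gig81]{Gig} S. Gigena, \emph{On a conjecture by E. Calabi}, Geom. Dedicata 11 (1981).

\bibitem[Hub57]{Hub} A. Huber, \emph{On subharmonic functions and differential geometry in the large}, Comment. Math. Helv. 32 (1957).

\bibitem[JM87]{JM} D. Johnson and J. Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in Discrete groups in geometry and analysis, Birkh\"auser, 1987.

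\bibitem[Kap07]{Kap} M. Kapovich, \emph{Convex projective structures on Gromov--Thurston manifolds}, Geom. Topol. 11 (2007).

\bibitem[Kla18]{Kla} B. Klartag, \emph{Isotropic constants and Mahler volumes}, Adv. Math. 330 (2018).

\bibitem[KL08]{KL} B. Kleiner and J. Lott, \emph{Notes on Perelman's papers}, Geom. Topol. 12 (2008).

\bibitem[LSZH15]{LSZH} A.-M. Li, U. Simon, G. Zhao and Z. Hu, \emph{Global affine differential geometry of hypersurfaces}, 2nd ed., De Gruyter, 2015.

\bibitem[Mar14]{Mar} L. Marquis, \emph{Around groups in Hilbert geometry}, in Handbook of Hilbert geometry, EMS, 2014.

\bibitem[Mil09]{Mil} P. Milley, \emph{Minimum volume hyperbolic 3-manifolds}, J. Topol. 2 (2009).

\bibitem[RSS26]{RSS} S. Riolo, A. Seppi and L. Slavich, \emph{Convex projective manifolds, symmetric spaces and geometric decompositions}, arXiv:2607.05662.

\bibitem[Som81]{Som} T. Soma, \emph{The Gromov invariant of links}, Invent. Math. 64 (1981).

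\bibitem[Tam26a]{Tam1} A. Tamburelli, \emph{Euler characteristic and flat cohomology of convex projective $4$-manifolds}, arXiv:2610.31085.

\bibitem[Tam26b]{Tam2} A. Tamburelli, \emph{Positivity of simplicial volume of convex projective manifolds}, arXiv:2611.20237.

\bibitem[Tho17]{Tho} N. Tholozan, \emph{Volume entropy of Hilbert metrics and length spectrum of Hitchin representations into $\mathrm{PSL}(3,\R)$}, Duke Math. J. 166 (2017).

\bibitem[Vin63]{Vin} E. B. Vinberg, \emph{The theory of convex homogeneous cones}, Trans. Moscow Math. Soc. 12 (1963).

\end{thebibliography}

\end{document}
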